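\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{enumerate}

\newcommand{\mz}{\mathbb{Z}}
\newcommand{\F}[1]{\mathbb{F}_{#1}}
\newcommand{\hd}{\widehat{d}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}

\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}

\title{Every free-by-free group has the Rapid Decay property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Rapid Decay property is preserved by extensions whose kernel is a non-elementary hyperbolic group, with no assumption on the monodromy. In particular every semidirect product $\F{n} \rtimes \F{k}$ satisfies Haagerup's inequality, with an exponent that depends neither on the ranks nor on the action. For a relatively hyperbolic kernel, the only obstruction comes from the peripheral subgroups.
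\end{abstract}

\maketitle

\section*{Introduction}

In \cite{Haagerup} Haagerup established two analytic facts about the free group $\F{n}$. The word length is conditionally negative definite, and the operator norm of a convolution is controlled by a weighted $\ell^2$-norm. The first fact gave rise to the Haagerup property, and the second one to the following notion.

\begin{defi}[\cite{Jolissaint}]
Let $G$ be a discrete group with a length function $|\cdot|$, and let $\lambda$ be its left regular representation. The group $G$ has the {\em Rapid Decay property (RD) with exponent $D$} with respect to $|\cdot|$ if there is a constant $C$ such that
$$\|\lambda(f)\| \leq C r^D \|f\|_2$$
for every $r \geq 1$ and every finitely supported function $f$ with support in $\{g : |g| \leq r\}$. When $G$ is finitely generated and no length is specified, a word length is understood.
\end{defi}

Free groups have RD with exponent $3/2$ \cite{Haagerup}. The property also holds for hyperbolic groups \cite{delaHarpe,Jolissaint}, for groups hyperbolic relative to subgroups with RD \cite{DrutuSapir}, and for mapping class groups \cite{BehrstockMinsky}. It passes to subgroups, with the restricted length, and an amenable group has it if and only if it has polynomial growth for the given length \cite{Jolissaint}. See \cite{Chatterji,Sapir} for surveys and applications.

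Neither of the two properties is stable under extensions: if $\F{k}$ is a non-abelian free subgroup of $\mathrm{SL}_2(\mz)$, then $\mz^2 \rtimes \F{k}$ has neither. Gautero \cite{Gautero} asked how much of this failure persists when $\mz^2$ is replaced by a free group. He showed that the non-linear free-by-free groups of Formanek and Procesi act properly on finite dimensional CAT(0) cube complexes, and he later treated a larger class of polynomially growing monodromies \cite{Gautero2}. Such an action gives the Haagerup property, and also RD \cite{ChatterjiRuane}.

As far as we know, RD for $\F{n} \rtimes \F{k}$ has so far been obtained in two ways. One is to assume polynomial distortion of the fibre, as in \cite{Jolissaint,ChatterjiGautero}. The other is to use a geometry of the whole group. This works when $k=1$, by relative hyperbolicity \cite{GauteroLustig,Ghosh,DahmaniLi}, when the extension is hyperbolic, and when the monodromy comes from homeomorphisms of a surface. In general the fibre is exponentially distorted, just as $\mz^2$ is in $\mz^2 \rtimes \F{k}$, and no such geometry is available. We show that no hypothesis on the monodromy is needed.

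\begin{theo}
\label{hyperbolic}
Let $1 \to H \to G \to Q \to 1$ be an exact sequence, with $G$ finitely generated and $H$ a non-elementary hyperbolic group. Then $H$ has RD with exponent $8$ with respect to the restriction of the word length of $G$. If $Q$ has RD with exponent $D$, then $G$ has RD with exponent $D+8$.
\end{theo}

\begin{coro}
\label{free}
\hfill
\begin{enumerate}
\item For $n \geq 2$, $k \geq 1$ and any morphism $\F{k} \to \Aut(\F{n})$, the group $\F{n} \rtimes \F{k}$ has RD with exponent $19/2$.
\item Let $1 = H_0 < H_1 < \cdots < H_s$ be normal subgroups of a finitely generated group $G$. If every $H_i/H_{i-1}$ is non-elementary hyperbolic and $G/H_s$ has RD, then $G$ has RD.
\item If a finitely generated subgroup of $\Out(\F{n})$, $n \geq 2$, has RD, then so does its preimage in $\Aut(\F{n})$.
\end{enumerate}
\end{coro}

We prove a more general statement, which locates the difference between $\F{n}$ and $\mz^2$. For $G=H$ it is the theorem of Dru\c{t}u and Sapir \cite{DrutuSapir}.

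\begin{theo}
\label{relative}
Let $G$ be a finitely generated group with word length $|\cdot|$. Let $H$ be a finitely generated normal subgroup which is non-elementary and hyperbolic relative to $P_1,\dots,P_N$. Assume that every $G$-conjugate of a $P_i$ is an $H$-conjugate of some $P_j$. Then $H$ has RD with respect to $|\cdot|$ if and only if every $P_i$ does. If this holds and $G/H$ has RD, then $G$ has RD.
\end{theo}

\begin{coro}
\label{toral}
Let $H$ be a torsion-free non-abelian group which is hyperbolic relative to free abelian subgroups $P_1,\dots,P_N$ of finite rank at least $2$, for instance a non-abelian limit group \cite{Dahmani}. A semidirect product $G = H \rtimes \F{k}$ has RD if and only if every $P_i$ has polynomial growth with respect to the word length of $G$.
\end{coro}

Here is the idea of the proof for a free kernel. An element of $H$ of length $r$ in $G$ is a reduced word which may have exponential length. However, it has only $O(r^2L)$ distinct subwords of each length $L$, and it contains no power with exponent larger than $O(r)$. Haagerup's argument cuts the three sides of a tripod at its centre, and it loses too much here because the centre may occupy exponentially many positions. We consider instead the largest scale at which the subword surrounding the centre, on some side, has already appeared earlier on that side. Maximality determines the position of the centre up to that scale, with polynomially many choices. The earlier copy lies on a leg shared with a second side, which can therefore predict how the first side continues beyond the centre. This prediction is then enough to align the third side.

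The reduction to the kernel with its distorted length is due to Garncarek \cite{Garncarek}. The use of straight-line programs for automorphisms comes from Schleimer \cite{Schleimer}, see also \cite{HLS}. The relations between compression, numbers of subwords and leftmost occurrences are familiar in the theory of Lempel--Ziv compression \cite{RRRS,KempaPrezza}. The bound on powers is modelled on an argument of Alibegovi\'c \cite{Alibegovic}. Triangles with no repetition near the centre are handled by the centroid method of \cite{ChatterjiRuane,DrutuSapir,Sapir}. The main new step is the counting argument of Section \ref{large}.

\section{Preliminaries}

\subsection{Notations}

Throughout, $G$, $H$ and $P_1,\dots,P_N$ are as in Theorem \ref{relative}. The case $N=0$ is that of Theorem \ref{hyperbolic}. We set $P_0 = \{1\}$. The length $|\cdot|$ is defined by a finite symmetric generating set $T$ of $G$ containing $1$.

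Let $S$ be a finite symmetric generating set of $H$, and let $d$ be the associated word metric. Let $\mathcal A$ be the disjoint union of $S$ and the sets $P_i \setminus \{1\}$. Let $\hG$ be the Cayley graph of $H$ with respect to $\mathcal A$, and $\hd \leq d$ its metric. Geodesics and Gromov products $(x|z)_y$ always refer to $\hG$. A geodesic $\sigma$ of length $n$ is identified with its sequence of vertices $\sigma(0),\dots,\sigma(n)$.

Two points are {\em $R$-close} if their $d$-distance is at most $R$, and {\em $R$-near} if their $\hd$-distance is at most $R$. A point is $R$-close or $R$-near to a path if it is so to one of its vertices. The $d$-ball $B_R$ of radius $R$ about $1$ is finite. When $N=0$ the two notions coincide.

The graph $\hG$ is hyperbolic. {\em Non-elementary} means that $H$ contains two elements acting loxodromically on $\hG$ with four distinct endpoints at infinity. This holds when $H$ is not virtually cyclic and no $P_i$ equals $H$ \cite{DGO}. For $t \in T$ let $\varphi_t(h) = tht^{-1}$. By the hypothesis on the $P_i$, these automorphisms of $H$ are bi-Lipschitz for both $d$ and $\hd$. Constants implicit in $O(\cdot)$ depend only on the groups and generating sets fixed above.

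Fix a well-ordering of $\mathcal A$. For $g \in H$ let $w(g)$ be the lexicographically least of the shortest words over $\mathcal A$ representing $g$. Every subword of $w(g)$ has the form $w(h)$, so {\em such a subword is determined by the element it represents}. We write $\sigma_{x,y}$ for the geodesic from $x$ to $y$ which reads $w(x^{-1}y)$. The {\em positions} of a word $w$ of length $n$ are the integers $0,\dots,n$, and $w[i,j]$ is the subword of length $j-i$ between positions $i$ and $j$.

\subsection{Relative geodesics}

Besides the Morse lemma in $\hG$, we use two results of Osin, namely \cite[Theorem 3.26]{Osin} and \cite[Proposition 3.2]{Osin2}. If $A$ is a left coset of $P_i$, an {\em $A$-edge} is an edge labelled by a letter of $P_i$ whose ends lie in $A$. A geodesic contains at most one $A$-edge. There is an integer $\nu \geq 1$ with the following properties.

\begin{enumerate}[(A)]
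\item Each vertex of a side of a geodesic triangle is $\nu$-close to one of the two other sides.
\item If a closed path consists of an $A$-edge and at most four geodesics, and contains no other $A$-edge, then the ends of this edge are $\nu$-close.
\end{enumerate}

\begin{lemma}
\label{thin}
\hfill
\begin{enumerate}
\item Let $\sigma$ and $\tau$ be geodesics from $y$ to $x$ and from $y$ to $z$. If $0 \leq i < (x|z)_y - \nu$, then $\sigma(i)$ is $\nu$-close to $\tau(i+\varepsilon)$ for some $|\varepsilon| \leq \nu$.
\item Suppose that the ends of a geodesic $\gamma$ are $R$-near the respective ends of a geodesic $\sigma$. Then every vertex of $\gamma$ is $(R+2\nu)$-near $\sigma$. The vertices at $\hd$-distance more than $R+2\nu$ from both ends of $\gamma$ are $2\nu$-close to $\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every vertex of a geodesic from $x$ to $z$ is at $\hd$-distance at least $(x|z)_y$ from $y$, so (1) follows from (A). By two applications of (A), each vertex of a side of a geodesic quadrilateral is $2\nu$-close to one of the other sides. This gives (2).
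\end{proof}

The next lemma is the usual description of the centre of a triangle, compare \cite{DrutuSapir}.

\begin{lemma}
\label{centre}
For every geodesic triangle with vertices $x,y,z$ there are $i \in \{0,\dots,N\}$ and points $a_x,a_y,a_z$ in one left coset of $P_i$ such that, for each side $[u,v]$, both $a_u$ and $a_v$ are $2\nu$-close to $[u,v]$.
\end{lemma}

\begin{proof}
By (A) there are vertices $p,p'$ of $[x,y]$, equal or consecutive in this order, with $p$ $\nu$-close to $[x,z]$ and $p'$ $\nu$-close to $[y,z]$. If $d(p,p') \leq \nu$, take $i=0$ and let all three points be $p$. Otherwise $(p,p')$ is an $A$-edge for some coset $A$ of some $P_i$. By (B), at least one other side contains an $A$-edge.

Suppose that $[x,z]$ contains an $A$-edge $(q,q')$, with $q'$ on the side of $z$, and that $[y,z]$ contains none. If $q' \neq p'$, apply (B) to the $A$-edge $(q',p')$ followed by $[p',y]$, $[y,z]$ and $[z,q']$. Thus $p'$ is $\nu$-close to all three sides, and we take $i=0$ and all three points equal to $p'$. The case where only $[y,z]$ contains an $A$-edge is symmetric.

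Suppose finally that $[x,z]$ and $[y,z]$ contain $A$-edges $(q,q')$ and $(o,o')$, with $q'$ and $o'$ on the side of $z$. Applying (B) at each of the three corners shows that the pairs $\{p,q\}$, $\{p',o\}$ and $\{q',o'\}$ are $\nu$-close. Take $a_x = p$, $a_y = p'$ and $a_z = q'$.
\end{proof}

Non-elementarity is used only through the following lemma.

\begin{lemma}
\label{prefix}
There are a finite set $\Omega \subset H$ and a constant $c_0$ such that, for every $g \in H$ and some $\omega \in \Omega$, all the vertices of $\sigma_{1,g}$ are $c_0$-close to $\sigma_{1,g\omega g^{-1}}$.
\end{lemma}

\begin{proof}
Let $\omega_1,\omega_2$ be independent loxodromic elements. The Gromov products at $1$ of distinct elements among $\omega_1^{\pm n}, \omega_2^{\pm n}$ are bounded independently of $n$. By hyperbolicity there is a constant $c$, independent of $n$, such that any point $x$ has Gromov product larger than $c$ with at most one of these four elements. Choose $n$ so large that each $\sigma_{1,\omega_i^n}$ has a vertex at $\hd$-distance more than $c+2\nu$ from both of its ends. Set $\Omega = \{\omega_1^n,\omega_2^n\}$.

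Given $g$, put $x = g^{-1}$ and choose $\omega \in \Omega$ with $(x|\omega)_1 \leq c$ and $(x|\omega^{-1})_1 \leq c$. Let $v$ be the vertex of $\sigma_{1,\omega}$ just mentioned. If $v$ were $2\nu$-close to $\sigma_{1,x}$, we would have $(x|\omega)_1 \geq \hd(1,v) - 2\nu > c$. Since $(1|\omega x)_\omega = (\omega^{-1}|x)_1$, the point $v$ is not $2\nu$-close to $\sigma_{\omega,\omega x}$ either. Hence it is $2\nu$-close to the fourth side $\sigma_{x,\omega x}$ of the quadrilateral.

Translating by $g$, we find that $g$ is $O(1)$-close to a vertex $v'$ of $\sigma_{1,g\omega g^{-1}}$. The path $\sigma_{g,v'}$ is a translate of one of finitely many paths, so all its vertices are $O(1)$-close to $v'$. Apply (A) to the triangle with vertices $1,g,v'$.
\end{proof}

\subsection{Two reductions}

Both lemmas are known. We recall the proofs in order to keep track of the exponents.

\begin{lemma}
\label{doubling}
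Suppose that $\|f * f'\|_2 \leq C r^D \|f\|_2 \|f'\|_2$ for all $r \geq 1$ and all non-negative functions $f,f'$ on $H$ supported in $\{|h| \leq r\}$. Then $H$ has RD with exponent $D$ with respect to $|\cdot|$.
\end{lemma}

\begin{proof}
The hypothesis extends to complex functions by taking absolute values. Let $f$ be supported in $\{|h| \leq r\}$. Put $u = f^* * f$, and let $a_j$ be the $\ell^2$-norm of the $2^j$-th convolution power of $u$. Then $a_0 \leq Cr^D\|f\|_2^2$ and $a_{j+1} \leq C(2^{j+1}r)^D a_j^2$. Since $\lambda(u)$ is self-adjoint and the canonical trace is faithful,
$$\|\lambda(f)\|^2 = \|\lambda(u)\| = \lim_{j} a_j^{2^{-j}} \leq a_0 \prod_{j \geq 0} \big(C(2^{j+1}r)^D\big)^{2^{-j-1}} \leq 4^D C^2 r^{2D} \|f\|_2^2. \qedhere$$
\end{proof}

\begin{lemma}[\cite{Garncarek}]
\label{extension}
If $H$ has RD with exponent $D_1$ with respect to $|\cdot|$, and $Q = G/H$ has RD with exponent $D_2$, then $G$ has RD with exponent $D_1+D_2$.
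\end{lemma}

\begin{proof}
Let $f$ be supported in the ball of radius $r$ of $G$. For each $q$ in the image of this ball choose a lift $\tilde q$ with $|\tilde q| \leq r$. Write $f = \sum_q f_q * \delta_{\tilde q}$, where $f_q$ is supported in $\{h \in H : |h| \leq 2r\}$, and put $F(q) = \|f_q\|_2$. For $\xi \in \ell^2(G)$ let $\Xi(q)$ be the norm of the restriction of $\xi$ to the coset $q$. The restriction of $f * \xi$ to a coset $p$ has norm at most
$$\sum_q \|\lambda(f_q)\| \, \Xi(q^{-1}p) \leq C(2r)^{D_1} (F * \Xi)(p).$$
Now apply RD in $Q$ to $F$, and use $\|F\|_2 = \|f\|_2$ and $\|\Xi\|_2 = \|\xi\|_2$.
\end{proof}

\section{Words of low complexity}

\subsection{Definition and recurrent positions}

\begin{definition}
Let $\kappa \geq 1$. A word $w$ of length $n$ has {\em complexity at most $\kappa$} if:
\begin{enumerate}[(C1)]
\item $n < 2^\kappa$;
\item for every $L \geq 1$, the word $w$ has at most $\kappa L$ distinct subwords of length $L$;
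\item for every word $W$ of length $L \geq 1$, at most $\kappa$ occurrences of $W$ in $w$ start in any given set of $L$ consecutive positions.
\end{enumerate}
For $\ell \geq 1$, a position $s$ is {\em $\ell$-recurrent} in $w$ if $\ell \leq s \leq n-\ell$ and $w[s-\ell,s+\ell]$ is a subword of $w[0,s]$.
\end{definition}

\begin{lemma}
\label{zones}
Let $w$ have complexity at most $\kappa$, and let $\ell \geq 1$. Each of the following sets is covered by $O(\kappa)$ intervals of length $\ell$:
\begin{enumerate}
\item the set of starting positions of the leftmost occurrences of the subwords of length $2\ell$;
\item the set of positions which are not $\ell$-recurrent.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $L = 2\ell$. Among the positions in (1) which lie in $[L,n-2L]$, choose a maximal subset $J$ whose elements are pairwise at distance at least $L$. If $j \in J$ and $j-L < i \leq j$, then $w[i,i+2L]$ contains the leftmost occurrence $w[j,j+L]$, so it is itself a leftmost occurrence. This yields $L \cdot \# J$ distinct subwords of length $2L$. By (C2), $\# J \leq 2\kappa$. Every position in (1) is within $2L$ of $J \cup \{0,n\}$, which proves (1).

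Suppose that $s \in [\ell,n-\ell]$ is not $\ell$-recurrent. Then the leftmost occurrence of $w[s-\ell,s+\ell]$ ends after $s$, so it starts in $(s-2\ell,s-\ell]$. Thus (2) follows from (1).
\end{proof}

\subsection{Complexity of the elements which are short in $G$}

\begin{proposition}
\label{complexity}
Let $r \geq 1$ be an integer and let $g \in H$ satisfy $|g| \leq r$. Then $w(g)$ has complexity $O(r^2)$, and every vertex $v$ of $\sigma_{1,g}$ satisfies $|v| = O(r^2)$.
\end{proposition}

Condition (C3) requires a preliminary lemma. For a geodesic $\sigma$ and two of its vertices $p,q$, let $[p,q]$ be the subpath between them, and set
$$\mathcal H(\sigma;p,q) = \{h \in H : hp \text{ is $2\nu$-close to } [p,q] \text{ and } hq \text{ is $2\nu$-close to } \sigma\}.$$
Let $\mu(\sigma)$ be the largest cardinality of these finite sets. The point of the lemma is that an automorphism changes $\mu$ only by an additive constant.

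\begin{lemma}
\label{overlap}
For every $R$ there is a constant $C$ with the following property. Let $t \in T$, and let $\sigma',\sigma$ be geodesics such that all the points of $\varphi_t(\sigma')$ are $R$-near $\sigma$. Then $\mu(\sigma') \leq \mu(\sigma) + C$.
\end{lemma}

\begin{proof}
Write $\varphi = \varphi_t$. Let $p',q'$ be vertices of $\sigma'$, and choose vertices $p,q$ of $\sigma$ which are $R$-near $\varphi(p'),\varphi(q')$. By the Morse lemma and Lemma \ref{thin}(2), the set $\varphi([p',q'])$ lies at bounded $\hd$-distance from $[p,q]$. Since $\varphi$ is Lipschitz, there is $R'$, depending only on $R$, such that for every $h \in \mathcal H(\sigma';p',q')$ the element $k = \varphi(h)$ satisfies
$$kp \text{ is $R'$-near } [p,q], \qquad kq \text{ is $R'$-near } \sigma.$$
Set $c = R'+2\nu+1$ and $c' = 2c+2R'+2\nu$, where we take $R'$ to be an integer.

Consider first those $h$ for which $kp$ is $c'$-near $p$ or $q$. Since $\varphi^{-1}$ is Lipschitz, $hp'$ is then at bounded $\hd$-distance from $p'$ or $q'$. It is also $2\nu$-close to a vertex of the geodesic $\sigma'$, and that vertex must lie a bounded number of steps from $p'$ or $q'$. So the number of possible points $hp'$, hence of such elements $h$, is bounded by a constant $C$ depending only on $R$.

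For any other $h$, the point $kp$ is $R'$-near a vertex $v$ of $[p,q]$ at $\hd$-distance more than $c'-R'$ from both $p$ and $q$. In particular $\hd(p,q) > 2c$. Let $p_1$ and $q_1$ be the vertices of $[p,q]$ at distance $c$ from $p$ and from $q$ respectively. They do not depend on $h$. Both ends of the geodesic $k[p,q]$ are $R'$-near $\sigma$, so $kp_1$ and $kq_1$ are $2\nu$-close to $\sigma$ by Lemma \ref{thin}(2). A vertex of $\sigma$ which is $2\nu$-close to $kp_1$ is $(2\nu+c+R')$-near $v$, and therefore lies in $[p_1,q_1]$. Thus $k \in \mathcal H(\sigma;p_1,q_1)$, and there are at most $\mu(\sigma)$ such elements.
\end{proof}

\begin{proof}[Proof of Proposition \ref{complexity}]
Write $g = t_1 \cdots t_r$ with $t_i \in T$, and put $\alpha_i = \varphi_{t_1} \circ \cdots \circ \varphi_{t_i}$, with $\alpha_0$ the identity. Let $\sigma = \sigma_{1,g}$. By Lemma \ref{prefix} there is $\omega \in \Omega$ such that all the vertices of $\sigma$ are $c_0$-close to $\gamma = \sigma_{1,\alpha_r(\omega)}$. The length of $\gamma$ is at most exponential in $r$, so (C1) holds with a constant $O(r)$.

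\begin{claim}
\label{slp}
There is a sequence $g_1,\dots,g_R$ in $H$, with $R = O(r)$ and $g_R = \alpha_r(\omega)$, in which every term either belongs to $S$ or is the product of two earlier terms. Moreover $|g_j| = O(r)$ for all $j$.
\end{claim}

\begin{proof}
Begin with the elements of $S$. Suppose that the elements of $\alpha_{i-1}(S)$ have been listed. For each $s \in S$ write $\varphi_{t_i}(s) = s_1 \cdots s_l$, a word over $S$ of bounded length, and append
$$\alpha_{i-1}(s_1s_2), \ \dots, \ \alpha_{i-1}(s_1 \cdots s_l) = \alpha_i(s).$$
In the same way obtain $\alpha_r(\omega)$ from $\alpha_r(S)$, and stop at this term. Each term is a conjugate of an element of bounded length by some $t_1 \cdots t_i$.
\end{proof}

Put $\gamma_j = \sigma_{1,g_j}$. If $g_j = g_kg_l$ with $k,l<j$, then $\gamma_j$, $\gamma_k$ and $g_k\gamma_l$ form a triangle. By (A) and induction on $j$, every vertex of $\gamma_j$ has length at most $j \cdot O(r)$ in $G$. This proves the assertion about the vertices of $\sigma$.

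\begin{claim}
For every $L \geq 1$ the word $w(g)$ has $O(r(L+r))$ distinct subwords of length $L$.
\end{claim}

\begin{proof}
We mark a vertex $b_j$ on each $\gamma_j$. If $g_j \in S$, let $b_j = 1$. Otherwise $g_j = g_kg_l$, and we let $b_j = \gamma_j(\lfloor (g_j|g_k)_1 \rfloor)$. By Lemma \ref{thin}(1), applied at both ends of $\gamma_j$, the vertices before $b_j$ are $3\nu$-near $\gamma_k$, and those after $b_j$ are $3\nu$-near $g_k\gamma_l$.

Set $E = \lceil c_0 \rceil + 3\nu R$ and $M = E+2\nu+1$. Both are $O(r)$. Apart from at most $2M$ exceptions, a subpath $[p,q]$ of $\sigma$ of length $L$ can be extended by $M$ edges on each side to a subpath $[p',q']$. We claim that there are an index $j$, an element $h \in H$ and vertices $u,v$ of $\gamma_j$ such that $hp'$ is $E$-near $u$, $hq'$ is $E$-near $v$, and $b_j$ is $1$-near the subpath $[u,v]$.

Start with $j=R$ and $h=1$, where the error is $c_0$. If $b_j$ is not $1$-near $[u,v]$, then $g_j$ is a product $g_kg_l$, and $u,v$ lie on the same side of $b_j$. We may then replace $\gamma_j$ by $\gamma_k$, or by $\gamma_l$ after a translation, and the error increases by at most $3\nu$. The index decreases, so the process stops within $R$ steps. This proves our assertion.

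The subpath $[u,v]$ has length $O(L+r)$. By Lemma \ref{thin}(2), the points $hp$ and $hq$ are $2\nu$-close to vertices of $[u,v]$. Hence
$$p^{-1}q \in B_{2\nu} \, \gamma_j(i)^{-1}\gamma_j(i') \, B_{2\nu},$$
where $\gamma_j(i)$ is $O(L+r)$ steps from $b_j$ and $|i-i'|$ differs from $L$ by at most $4\nu$. This leaves $O(L+r)$ possibilities for each of the $R$ indices $j$. The element $p^{-1}q$ determines the subword.
\end{proof}

Thus (C2) holds with a constant $O(r^2)$. To prove (C3), let $\tau_i$ be the geodesic $\sigma_{1,h}$ with $h = \varphi_{t_i} \circ \cdots \circ \varphi_{t_r}(\omega)$, so that $\tau_1 = \gamma$, and let $\tau_{r+1} = \sigma_{1,\omega}$. By the Morse lemma, $\varphi_{t_i}^{-1}(\tau_i)$ lies at uniformly bounded $\hd$-distance from $\tau_{i+1}$. Lemma \ref{overlap} gives $\mu(\tau_i) \leq \mu(\tau_{i+1}) + O(1)$, so $\mu(\gamma) = O(r)$. One more application, with $t=1$, gives $\mu(\sigma) = O(r)$.

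Suppose that a word of length $L$ occurs in $w(g)$ at positions $j_1 < \cdots < j_e < j_1+L$. Put $p = \sigma(j_1)$ and $q = \sigma(j_1+L)$. The $e$ distinct elements $\sigma(j_i)p^{-1}$ belong to $\mathcal H(\sigma;p,q)$. Therefore $e = O(r)$.
\end{proof}

\section{Counting triangles}

\subsection{The scale of a triangle}

Fix an integer $r \geq 1$. By Proposition \ref{complexity} there is $\kappa = O(r^2)$ such that $w(g)$ has complexity at most $\kappa$ whenever $g \in H$ and $|g| \leq r$. From now on a {\em triangle} is a triple $(x,y,z) \in H^3$, considered up to left translation, such that $x^{-1}y$, $y^{-1}z$ and $x^{-1}z$ have length at most $r$ in $G$.

Let $f_1,f_2,f_3$ be non-negative functions on $H$ supported in $\{|h| \leq r\}$. For a set $\mathcal T$ of triangles put
$$\Sigma(\mathcal T) = \sum_{(x,y,z) \in \mathcal T} f_1(x^{-1}y) f_2(y^{-1}z) f_3(x^{-1}z).$$
The sum over all triangles is $\langle f_1 * f_2, f_3 \rangle$.

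For each vertex $u$ of a triangle, let $s_u$ be the integer part of the Gromov product at $u$ of the two other vertices. A triangle has six {\em oriented sides}, the words $w(u^{-1}v)$. The {\em marked position} of the side from $u$ to $v$ is $s_u$. Let $\ell_0$ be the least power of $2$ which is at least $16\nu$.

\begin{definition}
A triangle is {\em recurrent} if, for some power of two $\ell \geq \ell_0$, the marked position of one of its oriented sides is $\ell$-recurrent. The largest such $\ell$ is the {\em scale} of the triangle.
\end{definition}

By (C1) there are at most $\kappa$ possible scales. In a triangle of scale $\ell$, no marked position is $2\ell$-recurrent.

\subsection{Recurrent triangles}
\label{large}

\begin{proposition}
\label{recurrent}
The set $\mathcal T_{\mathrm{rec}}$ of recurrent triangles satisfies
$$\Sigma(\mathcal T_{\mathrm{rec}}) \leq O(\kappa^4) \, \|f_1\|_2\|f_2\|_2\|f_3\|_2.$$
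\end{proposition}

\begin{proof}
Divide the recurrent triangles into at most $6\kappa$ classes, according to the scale $\ell$ and to an oriented side whose marked position is $\ell$-recurrent. It suffices to prove the bound $O(\kappa^3)\|f_1\|_2\|f_2\|_2\|f_3\|_2$ for one class $\mathcal T$. Renaming the vertices permutes the functions and replaces some of them by $h \mapsto f_i(h^{-1})$. We may therefore assume that the chosen side goes from $y$ to $x$, and that the sum to be estimated is
$$\sum_{\mathcal T} f_1(a)f_2(b)f_3(c), \qquad a = y^{-1}x, \quad b = y^{-1}z, \quad c = x^{-1}z.$$

Write $\sigma = \sigma_{y,x}$, $\tau = \sigma_{y,z}$, $\rho = \sigma_{x,z}$ and $s = s_y$. Let $\ell = 4m$, so that $m \geq 4\nu$. Let $j$ be the largest multiple of $m$ not exceeding $s$, and put
$$j_1 = j-2m, \quad j_2 = j-m, \quad j_3 = j+2m, \quad j_4 = j+3m, \qquad p_k = \sigma(j_k).$$
These positions exist because $s$ is $\ell$-recurrent in $w(a)$, and they satisfy
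$$s-3m < j_1 < j_2 \leq s-m, \qquad s+m < j_3 < j_4 \leq s+3m.$$
So $p_1,p_2$ lie on the part of $\sigma$ which follows $\tau$, and $p_3,p_4$ lie on the part which follows $\rho$. To the triangle we associate the pair
$$\beta = (y^{-1}p_3, \, y^{-1}p_4) \in H^2.$$
In the three claims below, all triangles belong to $\mathcal T$.

\begin{claim}
\label{first}
Given $a$, there are $O(\kappa)$ possibilities for $\beta$.
\end{claim}

\begin{proof}
The position $s$ is not $2\ell$-recurrent in $w(a)$. By Lemma \ref{zones}(2) it lies in one of $O(\kappa)$ intervals of length $8m$ which depend only on $a$. So there are $O(\kappa)$ possibilities for $j$, and $a$ and $j$ determine $\beta$.
\end{proof}

\begin{claim}
\label{second}
Given $b$, there are $O(\kappa^3)$ possibilities for $\beta$.
\end{claim}

\begin{proof}
Translate so that $y=1$. Then $\tau$ is given. The marked position of $w(b)$ is also $s$, and it is not $2\ell$-recurrent. As above, there are $O(\kappa)$ possibilities for $j$. By Lemma \ref{thin}(1) there are integers $|\varepsilon_k| \leq \nu$ such that
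\begin{equation}
\label{direct}
p_k \text{ is $\nu$-close to } \tau(j_k+\varepsilon_k) \qquad (k=1,2).
\end{equation}

Since $s$ is $\ell$-recurrent in $w(a)$, there is $s'$ with $\ell \leq s' \leq s-\ell$ and
$$w(a)[s'-\ell,s'+\ell] = w(a)[s-\ell,s+\ell].$$
Hence some $h_1 \in H$ satisfies $h_1p_k = \sigma(j_k+s'-s)$ for $k=1,\dots,4$. These four positions are at most $s'+3m \leq s-m$. By Lemma \ref{thin}(1), each $h_1p_k$ is $\nu$-close to $\tau(j_k+s'-s+\varepsilon'_k)$ for some $|\varepsilon'_k| \leq \nu$. The four new positions belong to $[s'-\ell,s'+\ell]$.

Let $w(b)[s''-\ell,s''+\ell]$ be the leftmost occurrence in $w(b)$ of $w(b)[s'-\ell,s'+\ell]$, and put $\Delta = s''-s$. Compose $h_1$ with the translation carrying the one subpath of $\tau$ to the other. We obtain $h \in H$ such that
\begin{equation}
\label{copy}
hp_k \text{ is $\nu$-close to } \tau(j_k+\Delta+\varepsilon'_k) \qquad (k=1,\dots,4).
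\end{equation}

Fix $j$ and the six integers $\varepsilon_k,\varepsilon'_k$, which amounts to $O(\kappa)$ choices. We count the possible values of $\Delta$. The subword
$$W = w(b)[\,j_1+\Delta+\varepsilon'_1, \ j_2+\Delta+\varepsilon'_2\,]$$
has length at least $m-2\nu \geq m/2$. By \eqref{direct} and \eqref{copy}, it represents an element of
$$B_{2\nu} \, \tau(j_1+\varepsilon_1)^{-1}\tau(j_2+\varepsilon_2) \, B_{2\nu}.$$
So there are $O(1)$ possibilities for the word $W$. Its starting position is within $2\ell$ of $s''-\ell$. By Lemma \ref{zones}(1), it lies in one of $O(\kappa)$ intervals of length $m$ which depend only on $b$. By (C3), a given word $W$ has $O(\kappa)$ occurrences starting in each of these intervals. Thus there are $O(\kappa^2)$ possibilities for $\Delta$.

Once $\Delta$ is fixed, \eqref{copy} leaves $O(1)$ possibilities for the elements $p_2^{-1}p_k = (hp_2)^{-1}(hp_k)$, $k=3,4$. Also \eqref{direct} leaves $O(1)$ possibilities for $p_2$. These elements determine $\beta$.
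\end{proof}

\begin{claim}
\label{third}
Given $\beta$ and $c$, there are $O(\kappa^2)$ possibilities for the triangle.
\end{claim}

\begin{proof}
Translate so that $x=1$. Then $\rho$ is given. Let $n$ be the length of $\sigma$. Since $n = (x|z)_y + (y|z)_x$, the integer $n-s$ is $s_x$ or $s_x+1$. For $k=3,4$ we therefore have
$$s_x - 3m \leq \hd(x,p_k) = n-j_k \leq s_x - m.$$
Apply Lemma \ref{thin}(1) at the vertex $x$. The point $p_k$ is $\nu$-close to some $\rho(e_k)$ with $|e_k-(n-j_k)| \leq \nu$.

The subword $w(c)[e_4,e_3]$ has length at least $m/2$ and represents an element of $B_\nu \, p_4^{-1}p_3 \, B_\nu$. As $\beta$ determines $p_4^{-1}p_3$, there are $O(1)$ possibilities for this subword. Its starting position $e_4$ is within $4m$ of $s_x$, and $s_x$ is not $2\ell$-recurrent in $w(c)$. By Lemma \ref{zones}(2) and (C3), there are $O(\kappa^2)$ possibilities for $e_4$, hence for $p_4$. Finally $p_4$ and $\beta$ determine $y$.
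\end{proof}

Let $\mathcal T_\beta$ be the set of triangles of $\mathcal T$ with a given value of $\beta$. Let $f_{1,\beta}$ and $f_{2,\beta}$ be the restrictions of $f_1$ and $f_2$ to the sets of values taken on $\mathcal T_\beta$ by $a$ and by $b$ respectively. A triangle is determined by $(a,b)$. The Cauchy--Schwarz inequality and Claim \ref{third} give
\begin{align*}
\sum_{\mathcal T_\beta} f_1(a)f_2(b)f_3(c)
&\leq \Big(\sum_{\mathcal T_\beta} f_1(a)^2f_2(b)^2\Big)^{1/2} \Big(\sum_{\mathcal T_\beta} f_3(c)^2\Big)^{1/2} \\
&\leq O(\kappa) \, \|f_{1,\beta}\|_2 \|f_{2,\beta}\|_2 \|f_3\|_2.
\end{align*}
By Claims \ref{first} and \ref{second},
$$\sum_\beta \|f_{1,\beta}\|_2^2 \leq O(\kappa)\|f_1\|_2^2, \qquad \sum_\beta \|f_{2,\beta}\|_2^2 \leq O(\kappa^3)\|f_2\|_2^2.$$
Summing over $\beta$ and applying Cauchy--Schwarz again gives the bound $O(\kappa^3)\|f_1\|_2\|f_2\|_2\|f_3\|_2$.
\end{proof}

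\subsection{Non-recurrent triangles}

This is the only place where RD for the peripheral subgroups is used.

\begin{proposition}
\label{nonrecurrent}
Assume that every $P_i$ has RD with exponent $D_0 \geq 0$ with respect to $|\cdot|$, where $D_0 = 0$ if $N=0$. Then the set $\mathcal T_0$ of non-recurrent triangles satisfies
$$\Sigma(\mathcal T_0) \leq O(\kappa^{3/2} r^{2D_0}) \, \|f_1\|_2\|f_2\|_2\|f_3\|_2,$$
where the implicit constant also depends on the RD constants of the $P_i$.
\end{proposition}

\begin{proof}
For each triangle choose $i$ and $a_x,a_y,a_z$ as in Lemma \ref{centre}, applied to the sides $\sigma_{x,y}$, $\sigma_{y,z}$ and $\sigma_{x,z}$. It suffices to treat the triangles with a fixed value of $i$.

Each $a_u$ is $(2\nu+1)$-near all three sides. Hence its $\hd$-distance to any vertex $v$ of the triangle is $s_v+O(1)$. So there is a constant $c_1$ such that, on each of the three sides $\sigma_{u,v}$, both $a_u$ and $a_v$ are $2\nu$-close to vertices within $c_1$ steps of the marked position.

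For $g \in H$ with $|g| \leq r$, let $\mathcal D(g)$ be the set of pairs $(\xi,\eta) \in H^2$ with the following property. For some position $s$ which is not $\ell_0$-recurrent in $w(g)$, both $\xi^{-1}$ and $g\eta^{-1}$ are $2\nu$-close to vertices of $\sigma_{1,g}$ within $c_1$ steps of $s$. By Lemma \ref{zones}(2), $\# \mathcal D(g) = O(\kappa)$. By Proposition \ref{complexity}, $|\xi g \eta^{-1}| = O(r^2)$ for every $(\xi,\eta) \in \mathcal D(g)$.

Define functions $F_k^{\xi,\eta}$ on $P_i$, for $k=1,2,3$, by
$$F_k^{\xi,\eta}(p) = f_k(\xi^{-1}p\eta) \quad \text{if } |\xi^{-1}p\eta| \leq r \text{ and } (\xi,\eta) \in \mathcal D(\xi^{-1}p\eta),$$
and by $0$ otherwise. They are supported on elements of length $O(r^2)$, and
$$\sum_{\xi,\eta} \|F_k^{\xi,\eta}\|_2^2 \leq O(\kappa) \|f_k\|_2^2.$$

Given a non-recurrent triangle, put $\xi = a_x^{-1}x$, $\eta = a_y^{-1}y$, $\zeta = a_z^{-1}z$, $p = a_x^{-1}a_y$ and $q = a_y^{-1}a_z$. These five elements determine the triangle, and its contribution to $\Sigma$ is $F_1^{\xi,\eta}(p) F_2^{\eta,\zeta}(q) F_3^{\xi,\zeta}(pq)$. By RD in $P_i$, the sum under consideration is at most
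$$\sum_{\xi,\eta,\zeta} \langle F_1^{\xi,\eta} * F_2^{\eta,\zeta}, F_3^{\xi,\zeta} \rangle \leq O(r^{2D_0}) \sum_{\xi,\eta,\zeta} \|F_1^{\xi,\eta}\|_2 \|F_2^{\eta,\zeta}\|_2 \|F_3^{\xi,\zeta}\|_2.$$
The last sum is the trace of a product of three matrices. It is bounded by the product of their Hilbert--Schmidt norms, which is at most $O(\kappa^{3/2})\|f_1\|_2\|f_2\|_2\|f_3\|_2$.
\end{proof}

\section{The Rapid Decay property and its exponent}

\begin{proof}[Proof of Theorems \ref{hyperbolic} and \ref{relative}]
If $H$ has RD with respect to $|\cdot|$, so do its subgroups. Conversely, assume that the $P_i$ have RD with exponent $D_0$, and put $D_1 = \max\{8, 2D_0+3\}$. Since $\kappa = O(r^2)$, Propositions \ref{recurrent} and \ref{nonrecurrent} give a constant $C$ such that
$$\langle f_1 * f_2, f_3 \rangle \leq C r^{D_1} \|f_1\|_2\|f_2\|_2\|f_3\|_2$$
for all non-negative functions on $H$ supported in $\{|h| \leq r\}$. Apply this with $2r$ in place of $r$ and with $f_3 = f_1 * f_2$. We obtain the hypothesis of Lemma \ref{doubling}, so $H$ has RD with exponent $D_1$ with respect to $|\cdot|$. When $N=0$ we have $D_1 = 8$. The assertions about $G$ follow from Lemma \ref{extension}.
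\end{proof}

\begin{proof}[Proof of Corollary \ref{free}]
The quotient $\F{k}$ has RD with exponent $3/2$, which gives (1). Item (2) follows by induction on $s$, since $G/H_1$ has a shorter series of the same kind. For (3), the kernel of $\Aut(\F{n}) \to \Out(\F{n})$ is $\F{n}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{toral}]
The group $H$ is non-elementary. The conjugates of the $P_i$ are exactly its maximal non-cyclic abelian subgroups, so every automorphism permutes them. An abelian group has RD with respect to a length if and only if it has polynomial growth for this length. Now apply Theorem \ref{relative} for one implication, and the passage of RD to subgroups for the other.
\end{proof}

\begin{remark}
Theorem \ref{hyperbolic} is false for $H = \mz$. Let $F,F'$ be free groups of rank $2$, and write $\bar u \in \mz^2$ for the abelianization of $u$. Let $K$ be the central extension of $F \times F'$ by $\langle z \rangle$ in which $[u,v] = z^{\langle \bar u,\bar v \rangle}$ for $u \in F$ and $v \in F'$. Choose automorphisms of $F$ and $F'$ inducing a hyperbolic matrix $A \in \mathrm{SL}_2(\mz)$ and its inverse transpose. They define an automorphism of $K$ which fixes $z$. Let $G = K \rtimes \langle t \rangle$ be the associated semidirect product.

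The quotient $G/\langle z \rangle$ has RD by Corollary \ref{free}(2). On the other hand $[t^jut^{-j},v] = z^{\langle A^j\bar u,\bar v\rangle}$ has length $O(j)$, and the exponent grows exponentially for suitable $u,v$. Products of such elements give exponentially many, in $r$, powers of $z$ of length $O(r^2)$. So $G$ does not have RD.
\end{remark}

\begin{remark}
We do not decide whether $\Out(\F{n})$ has RD for $n \geq 3$. By Corollary \ref{free}(3), a positive answer would carry over to $\Aut(\F{n})$. In any case, the exponential distortion of the inner automorphisms is not an obstruction. Our argument counts triangles and produces no action on a space with walls, so it says nothing about the Haagerup property of the groups considered here.
\end{remark}

\end{document}
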